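\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thmx}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmkx}[thmx]{Remark}
\numberwithin{equation}{subsection}
\makeatletter
\let\c@equation\c@subsubsection
\makeatother

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PS}{\mathrm{PS}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ov}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
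\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\csum}{\widehat{\bigoplus}}

\title{Unitary completions of locally analytic principal series in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split $p$-adic reductive group and let $\delta$ be a continuous $p$-adic character of a Borel subgroup. By a result of Emerton, the locally analytic principal series of $\delta$ can have a nonzero unitary completion only if $\delta$ has non-negative slope. We prove the converse when $G$ has relative semisimple rank at most two, with no condition on $p$, on the base field, or on the weight of $\delta$. This covers $\GL_3$, $\mathrm{GSp}_4$, $G_2$ and the quasi-split unitary groups in at most five variables. In higher rank we obtain the converse when every connected component of the support of the slope has at most two vertices. The proof studies a completed Koszul complex by restricting it to a cocompact lattice and to a solvable subgroup.
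\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be the group of $\Qp$-points of a connected reductive group and let $E/\Qp$ be a finite extension. Completed cohomology and the $p$-adic local Langlands correspondence produce unitary Banach representations of $G$ over $E$. These are usually studied through explicit locally algebraic or locally analytic representations mapping to them. It is therefore a basic problem, raised by Breuil, to decide which explicit representations admit a nonzero map to a unitary Banach representation. In the language of Emerton \cite{Em05}, one asks when the universal unitary completion is nonzero. For locally algebraic representations this is the subject of the Breuil--Schneider conjecture \cite{BS}. We consider locally analytic principal series, the representations attached to points of eigenvarieties. Their weights are arbitrary, and most of them have no locally algebraic vectors.

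Suppose that $G$ is quasi-split, with opposite Borel subgroups $B=TN$ and $\ov B=T\ov N$. Let $\Delta$ be the set of simple relative roots of $B$, and let $T^+\subset T$ be the monoid defined by $|\alpha(t)|\le1$ for $\alpha\in\Delta$. For a continuous character $\delta:T\to E^\times$, let
\[
\PS(\delta):=\{f:G\to E\text{ locally analytic}\mid f(\ov bg)=\delta(\ov b)f(g)\text{ for all }\ov b\in\ov B\},
\]
with $G$ acting by right translation. Its universal unitary completion $\widehat{\PS}(\delta)$ is nonzero if and only if $\PS(\delta)$ has a nonzero continuous $G$-invariant seminorm. We call $\delta$ \emph{positive} if $|\delta(t)|\le1$ for all $t\in T^+$. Emerton showed that positivity is necessary for $\widehat{\PS}(\delta)\ne0$ (see \cite[\S1]{Em05} and \cite[\S4.4]{Em06}). Our main result is that it is also sufficient in rank at most two.

\begin{thmx}[Theorem \ref{thm:main}]\label{thmA}
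Suppose that $\#\Delta\le2$. Then $\widehat{\PS}(\delta)\neq0$ if and only if $\delta$ is positive.
\end{thmx}

By restriction of scalars, the theorem applies to the locally $\Qp$-analytic principal series of $\GL_2(L)$, $\GL_3(L)$, $\mathrm{GSp}_4(L)$ and $G_2(L)$ for every finite extension $L/\Qp$. It also applies to the quasi-split groups $U_3$, $U_4$, $U_5$ and ${}^3D_4$ over $L$. When $\PS(\delta)$ is topologically irreducible, as it is for a general weight, the seminorm is a norm (Corollary \ref{cor:norm}).

A character is positive exactly when $|\delta|=\prod_{\alpha\in\Delta}|\alpha|^{s_\alpha}$ with all $s_\alpha\ge0$. We call $\{\alpha\mid s_\alpha>0\}$ the \emph{support} of $\delta$ and view it as a subdiagram of the relative Dynkin diagram. Theorem \ref{thmA} is a special case of the following statement for groups of any rank.

\begin{thmx}[Theorem \ref{thm:main}]\label{thmB}
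Suppose that $\delta$ is positive and that every connected component of its support has at most two vertices. Then $\widehat{\PS}(\delta)\ne0$.
\end{thmx}

\begin{rmkx}
Let us compare with earlier results. For $\GL_2(\Qp)$, the non-vanishing is due to Berger--Breuil \cite{BB} and Colmez \cite{Co}. Their proofs use $(\varphi,\Gamma)$-modules and give much more information about the completion. For $\GL_2(L)$, De Ieso \cite{DI} describes the completion as a quotient of a space of $C^r$-functions, but this description does not show whether the quotient is nonzero. The case of unitary $\delta$ is elementary, and the completion is then computed by Breuil--Herzig \cite[\S3]{BH}. For $\GL_n(L)$, further examples come from patched eigenvarieties \cite{BHS}, which reach those $\delta$ that occur on automorphic components of trianguline varieties. Our proof does not use Galois representations.
\end{rmkx}

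\begin{rmkx}
We do not settle the question when the support of $\delta$ has a component with three or more vertices. The bound on the rank is used only in Proposition \ref{prop:contract}. We also make no claim about the existence of admissible completions.
\end{rmkx}

We now outline the proof. In \S\ref{sec:koszul}, we realize $\widehat{\PS}(\delta)$ as the Hausdorff quotient of $H_0$ of a Koszul complex of Banach spaces, whose length is the rank. This complex is a completion of the resolution of Kohlhaase--Schraen \cite{KS}. For generic $\delta$, we show that if the completion vanishes, then so does its analogue for the transposed complex. This is a weak Banach form of the Bernstein--Zelevinsky duality of Strauch--Wu \cite{SW}. We prove it directly, by the method of Amice--V\'elu and Vishik as it is used in \cite{Em05,Em07}.

In \S\ref{sec:lattice}, we restrict the complex to a cocompact lattice. This shows that vanishing of the completion is an open condition on $\delta$, so that we may take $\delta$ generic. Vanishing then forces the complex to be split exact at both ends. In rank two, an Euler characteristic computation on finite quotients of the lattice shows that it is also exact in the middle. This step is modelled on the use of duality and direct finiteness for Novikov homology by Hillman--Kochloukova \cite{HK}.

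In \S\ref{sec:whittaker}, we show that the complex is not contractible when $\delta$ is positive and generic. We take its cohomology with coefficients in a Whittaker character valued in a completed cyclotomic field, as in Colmez's Kirillov model for $\GL_2(\Qp)$ \cite{Co2}. A theorem of Tate \cite{Tate} shows that only the open Bruhat cell contributes, and its contribution is computed by hand. The two conclusions are combined in \S\ref{sec:proof}.

\section{Notations and preliminaries}

\subsection{Coefficients and groups}
A nonzero seminorm on $\PS(\delta)\otimes_EE'$ is nonzero on $\PS(\delta)$. We may therefore enlarge $E$, and we assume that it splits our group. All norms are ultrametric, and $\csum$ denotes the space of families tending to zero. A \emph{unitary} representation is an $E$-Banach space with a continuous action by isometries. Every closed subspace of an $E$-Banach space is complemented \cite[Prop.~10.5]{NFA}.

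Algebraic groups are written in boldface and Lie algebras in gothic letters. We write $W$ for the relative Weyl group and fix representatives of its elements in the normalizer of $T$, with $1$ representing the identity. Let $\nu:\mathbf G_m\to\mathbf T$ be the sum of the positive absolute coroots. It is defined over $\Qp$, and $\langle\beta,\nu\rangle=2$ for every simple absolute root $\beta$. We write $\kappa\in\mathrm{Hom}_{\Qp}(\ft,E)$ for the derivative of $\delta$.

\begin{defn}\label{def:generic}
We say that $\delta$ is \emph{generic} if
\begin{enumerate}
\item $\langle\kappa,\beta^\vee\rangle\notin\Z$ for every absolute root $\beta$, and
\item $\langle\kappa,w\nu-\nu\rangle\notin\Z$ for every $w\ne1$ in $W$.
\end{enumerate}
\end{defn}

Since $w\nu\neq\nu$ for $w\ne1$, these conditions exclude a countable union of affine hyperplanes.

\subsection{Iwahori subgroups}
From here until the end of \S\ref{sec:whittaker}, $\mathbf G$ is semisimple and simply connected, of relative rank $r\ge1$. Let $T_0$ be the maximal compact subgroup of $T$. Let $I=\ov N_0T_0N_0$ be the Iwahori subgroup of an alcove in the apartment of $T$. For $t\in T^+$, we have $tN_0t^{-1}\subset N_0$ and $t^{-1}\ov N_0t\subset\ov N_0$. We put $X:=G/I$. The $N$-orbits on $X$ are represented by the points $twI$ with $t\in T/T_0$ and $w\in W$.

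Let $\fg_0=\ov\fn_0\oplus\ft_0\oplus\fn_0$ be the Iwahori lattice in $\fg$. It is stable under $I$, and $\fn_0$ is stable under $T^+$. For large $s$, the group $I_s:=\exp(p^s\fg_0)$ is open and normal in $I$. In exponential coordinates it is the group of points of a rigid analytic polydisc group with an Iwahori decomposition. We put $N_s:=N\cap I_s$.

We fix a basis $t_1,\dots,t_r$ of $T/T_0$ with $|\alpha(t_i)|<1$ for all $i$ and all $\alpha\in\Delta$. To obtain one, choose a primitive $t_1$ with this property, extend it to a basis, and multiply the other members by a large power of $t_1$.

\subsection{Analytic functions on the big cell}
Let $\cA_s\subset\PS(\delta)$ be the space of functions supported on $\ov BI=\ov BN_0$ whose restriction to $I$ is rigid analytic on each coset of $I_s$. We give it the maximum of the Gauss norms. We fix $s$ so large that $\delta$ is rigid analytic on $T\cap I_s$. Restriction to $N_0$ then identifies $\cA_s$ isometrically with the space of functions that are rigid analytic on each coset of $N_s$. The group $I$ acts on $\cA_s$ by isometries, and this action is locally analytic for the operator norm.

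Let $\cP\subset\cA_s$ be the space of restrictions to $N_0$ of polynomial functions on $\mathbf N$, and let $e\in\cP$ be the constant function $1$. For $t\in T^+$ we define an operator of norm at most $1$ on $\cA_s$ by
\[
(\tau_tf)(n):=f(tnt^{-1})\qquad(n\in N_0).
\]
We fix a power $z$ of $t_1$ so large that conjugation by $z$ maps each rigid coset of $N_s$ in $N_0$ into the rigid group of $N_{s+1}$.

\begin{lem}\label{lem:tau}
\begin{enumerate}
\item The operator $\tau_z$ is a norm limit of finite rank operators which depend on only finitely many derivatives of $f$ at $1$.
\item For $s'\ge s$ and large $m$, the operator $\tau_z^m$ maps $\cA_{s'}$ continuously to $\cA_s$.
\item There is a $\tau_z$-stable decomposition $\cA_s=F\oplus F'$, where $F\subset\cP$ is finite dimensional and $\tau_z$ has spectral radius less than $|\delta(z)|$ on $F'$. The projector onto $F$ preserves every closed $\tau_z$-stable subspace.
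\end{enumerate}
\end{lem}

\begin{proof}
For (1), truncate the Taylor series of $f$ at $1$. Part (2) holds because $z$ contracts $\mathbf N$. By (1), $\tau_z$ is compact. Let $F$ be the sum of its generalized eigenspaces for eigenvalues of absolute value at least $|\delta(z)|$. Riesz theory \cite{Serre} provides $F'$ and shows that the projector is a limit of polynomials in $\tau_z$. Since $F=\tau_zF$, the elements of $F$ are given on all of $N_0$ by their Taylor series at $1$. In root coordinates the monomials are eigenvectors of $\tau_z$, with eigenvalues tending to $0$. Hence $F\subset\cP$.
\end{proof}

\section{The completed Koszul complex}\label{sec:koszul}

In \S\ref{ss:pres}, we express the non-vanishing of $\widehat{\PS}(\delta)$ in terms of commuting operators on a Banach space. In \S\ref{ss:adj}, we give a criterion for it in terms of a single vector. In \S\ref{ss:dual}, we apply this criterion to the transposed operators.

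\subsection{A presentation}\label{ss:pres}
For $x=gI\in X$, let $\Omega_x$ be the compact open subset $\ov B\backslash\ov BIg^{-1}$ of $\ov B\backslash G$. Let $\cA_x:=g\cA_s\subset\PS(\delta)$, with the norm transported by $g$. Its elements are supported on $\Omega_x$. We obtain a unitary representation
\[
\cB:=\csum_{x\in X}\cA_x .
\]
For $t\in T^+$, the \emph{$t$-successors} of $x$ are the points of $gItI/I$. These are the points $gntI$ with $n\in N_0/tN_0t^{-1}$, and their sets $\Omega_y$ partition $\Omega_x$. Cutting $f\in\cA_s$ along this partition gives
\begin{equation}\label{eq:cut}
f=\sum_{n\in N_0/tN_0t^{-1}}nt\,f_n,\qquad f_n:=\delta(t)^{-1}\tau_t(n^{-1}f)\in\cA_s .
\end{equation}
Let $V_t$ be the $G$-endomorphism of $\cB$ sending $f\in\cA_x$ to the family of its restrictions to the $\Omega_y$, where $y$ runs over the $t$-successors of $x$. We have $\|V_t\|\le|\delta(t)|^{-1}$ and $V_tV_{t'}=V_{tt'}$, and $V_t=1$ for $t\in T_0$. We write $K(\cB)$ for the Koszul complex of $1-V_{t_1},\dots,1-V_{t_r}$, and
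\[
D:\cB^r\to\cB,\qquad (b_i)\mapsto\sum_i(1-V_{t_i})b_i
\]
for its last differential.

\begin{prop}\label{prop:pres}
The following are equivalent, and they imply that $\delta$ is positive.
\begin{enumerate}
\item $\widehat{\PS}(\delta)\ne0$.
\item There is a nonzero continuous $G$-map $\phi$ from $\cB$ to a unitary representation such that $\phi V_t=\phi$ for all $t\in T^+$.
\item The image of $D$ is not dense.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (2) implies (3). Given (3), let $\phi$ be the quotient map by the closure of the image of $D$. For $t\in T^+$ there is a monomial $t'$ in the $t_i$ such that $tt'$ is also a monomial modulo $T_0$. Then $\phi V_t=\phi V_{t'}V_t=\phi$, which gives (2). If $|\delta(t)|>1$ for some $t\in T^+$, then $\|V_t\|<1$ and (2) fails.

Assume (1), and let $\Phi$ be a nonzero continuous $G$-map from $\PS(\delta)$ to a unitary representation. Its restrictions to the $\cA_x$ define a map $\phi$ with $\phi V_t=\phi$. The $\cA_x$ span $\PS(\delta)$ by \eqref{eq:cut} and Lemma \ref{lem:tau}(2), so $\phi\ne0$.

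Assume (2). For $f\in\PS(\delta)$ supported on $\Omega_x$, let $\Phi_x(f)$ be the sum of the $\phi(f|_{\Omega_y})$ over the $z^m$-successors $y$ of $x$. This is defined for large $m$, is independent of $m$, and is continuous in $f$. If $y$ is any successor of $x$, then $\Phi_x=\Phi_y$ on functions supported on $\Omega_y$. The $\Phi_x$ will therefore glue to a nonzero continuous $G$-map on $\PS(\delta)$, provided that each point of $\Omega_x\cap\Omega_{x'}$ lies in $\Omega_y$ for a common successor $y$ of $x$ and $x'$.

By translation we may take this point to be the base point. Then $x=\ov nuI$ and $x'=\ov n'u'I$ with $\ov n,\ov n'\in\ov N$ and $u,u'\in T$. Choose $t,t'\in T^+$ with $ut=u't'$ and $(ut)^{-1}\ov n^{-1}\ov n'(ut)\in\ov N_0$. Then $y=\ov nutI=\ov n'u't'I$ is as required.
\end{proof}

\subsection{An adjunction}\label{ss:adj}
The next result is a version of Emerton's adjunction formula \cite{Em07} in which the target is unitary but need not be admissible.

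\begin{prop}\label{prop:adj}
Let $\delta$ be generic. Let $N_0'\subset N$ be a compact open subgroup with $tN_0't^{-1}\subset N_0'$ for all $t\in T^+$. Suppose that a unitary representation $\Pi$ contains a nonzero $N_0'$-fixed locally analytic vector $v$ with
\[
\sum_{n\in N_0'/tN_0't^{-1}}ntv=\delta(t)v\qquad(t\in T^+).
\]
Then the image of $D$ is not dense.
\end{prop}

\begin{proof}
View compactly supported functions on $N$ as elements of $\PS(\delta)$ supported on the big cell. Let $\cS$ be the space of locally constant ones and $\cS^{\mathrm{pol}}=E[\mathbf N]\otimes\cS$ the space of locally polynomial ones. For $t\in T$, the functions $nt1_{N_0'}$ form a basis of the $tN_0't^{-1}$-invariants of $\cS$. The hypothesis says that the assignments $nt1_{N_0'}\mapsto ntv$ are compatible as $t$ varies. They define a $B$-map from $\cS$ to the locally analytic vectors of $\Pi$.

The Verma module of highest weight $\kappa$ is simple by Definition \ref{def:generic}(1). It has the same character as $E[\mathbf N]$, so it maps isomorphically onto $E[\mathbf N]$. Hence $U(\fg)\otimes_{U(\mathfrak b)}\cS\simeq\cS^{\mathrm{pol}}$, and we obtain a $(\fg,B)$-map $\Phi:\cS^{\mathrm{pol}}\to\Pi$. We have $\Phi(e)\ne0$ because $e$ generates $\cS$ under $B$.

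We claim that $\Phi$ is bounded on $\cP$. Let $P\subset\cP$ be a finite dimensional subspace which contains $F$ and is stable under $N_0$ and $\tau_z$. Such subspaces exhaust $\cP$. Let $c_P$ be the norm of $\Phi|_P$, and let $\mathrm{pr}'$ be the projector onto $F'$. Fix $m$ with $\|\delta(z)^{-m}\tau_z^m\mathrm{pr}'\|\le1/2$. Apply \eqref{eq:cut} with $t=z^m$ to $f\in P$, and split each $n^{-1}f$ according to $F\oplus F'$. Since $\Pi$ is unitary, we get $c_P\le\max(C,c_P/2)$, where $C$ depends only on $m$ and $\Phi|_F$. Thus $c_P\le C$, as claimed.

Let $\cP_s\subset\cA_s$ be the dense subspace of functions that are polynomial on each coset of $N_s$. For $f\in\cP_s$ and $t$ a positive power of $z$, the $f_n$ in \eqref{eq:cut} lie in $\cP$. So $\Phi$ is bounded on $\cP_s$ and extends to $\cA_s$. By continuity, the extension commutes with $T_0N_0$ and satisfies
\begin{equation}\label{eq:Phi}
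\Phi(f)=\sum_nnt\,\Phi(f_n)\qquad(f\in\cA_s,\ t\in T^+).
\end{equation}

It remains to prove that $\Phi$ commutes with $I$. Choose $s'\ge s$ such that $\Phi(e)$ is analytic for $I_{s'}$. Then so is every vector of $\Phi(\cP)=U(\fg)\Phi(e)$. Summing the exponential series in $\cA_s$ and in $\Pi$ gives $\Phi(jf)=j\Phi(f)$ for $j\in I_{s'}$ and $f\in\cP$. Now let $g\in I$ and $f\in\cP_s$. Take $t=z^m$ with $t^{-1}\ov N_0t\subset I_{s'}$. Since $I=N_0T_0\ov N_0$, we can write $gnt=n'tj_n$ with $n'\in N_0$ and $j_n\in T_0I_{s'}$. As $n$ runs over $N_0/tN_0t^{-1}$, so does $n'$, and $gf=\sum n't(j_nf_n)$ is the decomposition \eqref{eq:cut} of $gf$. Therefore
\[
\Phi(gf)=\sum_nn't\,\Phi(j_nf_n)=\sum_ngnt\,\Phi(f_n)=g\Phi(f).
\]
So $\Phi$ induces a nonzero $G$-map $\phi:\cB\to\Pi$, and \eqref{eq:Phi} says that $\phi V_t=\phi$.
\end{proof}

\subsection{The transposed complex}\label{ss:dual}
Let $\cB':=\csum_x\cA_x^*$, where $\cA_x^*$ is the Banach dual. It is again a unitary representation. Let $V_t'$ be the transpose of $V_t$ on $\cB'$, and define $D':\cB'^{\,r}\to\cB'$ using the operators $1-V'_{t_i}$.

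\begin{prop}\label{prop:dual}
Let $\delta$ be generic. If $D$ has dense image, then so does $D'$.
\end{prop}

\begin{proof}
Suppose that the image of $D'$ is not dense. As in Proposition \ref{prop:pres}, we get a nonzero map $\phi:\cB'\to\Pi$ to a unitary representation with $\phi V_t'=\phi$ for all $t\in T^+$. Let $\ev_x\in\cA_x^*$ be evaluation at $1\in G$, and put $v:=\phi(\ev_I)$. This vector is locally analytic and fixed by $\ov N_0$.

If $v=0$, then $\phi$ kills $U(\fg)\ev_I$, and hence kills $\tau_z^*\cA_s^*$ by Lemma \ref{lem:tau}(1). The $G$-translates of the latter space topologically span a subspace containing the image of $V_z'$. This would give $\phi=\phi V_z'=0$. So $v\ne0$.

The points of which $I$ is a $t$-successor are the $\ov nt^{-1}I$ with $\ov n\in\ov N_0/t^{-1}\ov N_0t$. For $\ov b\in\ov B$ we have $\ev_{\ov bI}=\delta(\ov b)\,\ov b\,\ev_I$. Thus $\phi V_t'=\phi$ gives
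\[
\sum_{\ov n\in\ov N_0/t^{-1}\ov N_0t}\ov nt^{-1}v=\delta(t)v .
\]
Since $\mathbf G$ is quasi-split, it has a pinning defined over $\Qp$. The associated Chevalley involution $\theta$ is then defined over $\Qp$. It inverts $T$ and exchanges $N$ and $\ov N$. The twist of $\Pi$ by $\theta$ satisfies the hypothesis of Proposition \ref{prop:adj} with $N_0'=\theta^{-1}(\ov N_0)$. Hence the image of $D$ is not dense.
\end{proof}

\section{Restriction to a cocompact lattice}\label{sec:lattice}

In \S\ref{ss:regular}, we turn density of the image of $D$ into the existence of a right inverse, and we deduce that it is an open condition on $\delta$. In \S\ref{ss:contract}, we construct a contracting homotopy when $r\le2$.

\subsection{Regular operators}\label{ss:regular}
By Borel--Harder \cite{BoHa}, $G$ has a discrete cocompact subgroup $\Gamma$. It is finitely generated and linear in characteristic zero. So it is residually finite, and after passing to a subgroup of finite index we may assume that it is torsion-free. Then $\Gamma$ acts freely on $X$ with finitely many orbits. Let $Q$ be the sum of the $\cA_x$ over a set of representatives. We have $\cB=\csum_{\gamma\in\Gamma}\gamma Q$ and $\cB'=\csum_{\gamma\in\Gamma}\gamma Q^*$.

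\begin{defn}
Let $Q_1,Q_2$ be Banach spaces. A continuous $\Gamma$-map $S:\csum\gamma Q_1\to\csum\gamma Q_2$ is \emph{regular} if $S(q)=\sum_\gamma\gamma S_\gamma(q)$ for $q\in Q_1$, where the \emph{coefficients} $S_\gamma:Q_1\to Q_2$ tend to $0$ in norm.
\end{defn}

We have $\|S\|=\max_\gamma\|S_\gamma\|$. Regular operators are closed under composition and norm limits. Replacing each $S_\gamma$ by $S_{\gamma^{-1}}^*$ defines the transpose of $S$, which is a regular operator for the dual spaces. The operators $V_t$ and $V_t'$ are regular and have finitely many nonzero coefficients. By Lemma \ref{lem:tau}(1), the coefficients of $V_z$ and $V_z'$ are norm limits of finite rank operators.

\begin{lem}\label{lem:right}
If $D$ has dense image, then it has a regular right inverse. The same holds for $D'$.
\end{lem}

\begin{proof}
Since $z$ is a power of $t_1$, we have $1-V_z=DS_0$ with $S_0$ regular. Choose a finite rank map $R:Q\to\cB$ with $\|V_z|_Q-R\|<1$. By density we may assume that $R$ takes values in the image of $D$. Then $R=DS_1$ for a finite rank map $S_1:Q\to\cB^r$. Having finite rank, $S_1$ extends to a regular operator. The operator
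\[
D(S_0+S_1)=1-(V_z-DS_1)
\]
has a regular inverse, given by a geometric series. The proof for $D'$ is the same.
\end{proof}

\begin{lem}\label{lem:open}
Suppose that $D$ has dense image for $\delta$. Then the same is true for some generic $\delta'$ with $|\delta'|=|\delta|$.
\end{lem}

\begin{proof}
Extend $\log:T_0\to\ft$ to $T$ by sending each $t_i$ to $0$. For small $\lambda\in\mathrm{Hom}_{\Qp}(\ft,E)$, put $\delta_\lambda:=\delta\cdot\exp(\lambda\circ\log)$. Then $|\delta_\lambda|=|\delta|$, and $\delta_\lambda$ has derivative $\kappa+\lambda$. Restriction to $N_0$ identifies the spaces $\cA_s$ for the various $\delta_\lambda$. Under this identification, the action of a given element of $I$ is changed by multiplication by a function that tends to $1$ in $\cA_s$ as $\lambda\to0$.

By \eqref{eq:cut}, the finitely many coefficients of $D$ therefore vary continuously with $\lambda$ in operator norm. Having a regular right inverse is an open condition, so Lemma \ref{lem:right} shows that $D$ is surjective for all small $\lambda$. A ball is not covered by countably many affine hyperplanes, so we may choose $\delta_\lambda$ generic.
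\end{proof}

\subsection{A contracting homotopy}\label{ss:contract}

\begin{prop}\label{prop:contract}
Suppose that $r\le2$, that $\delta$ is generic, and that $D$ has dense image. Then $K(\cB)$ has a contracting homotopy consisting of regular operators.
\end{prop}

\begin{proof}
By Proposition \ref{prop:dual} and Lemma \ref{lem:right}, there are regular operators $S$ and $S_i'$ with $DS=1$ and $\sum_i(1-V'_{t_i})S_i'=1$. Transpose the second identity. Restrict the result from $Q^{**}$ to $Q$, and compose it with a continuous projection $Q^{**}\to Q$. We obtain regular endomorphisms $L_i$ of $\cB$ with
\[
\sum_iL_i(1-V_{t_i})=1 .
\]
If $r=1$, this shows that $D$ is invertible and we are done.

Let $r=2$, and write the complex as $0\to\cB\xrightarrow{D_2}\cB^2\xrightarrow{D}\cB\to0$. The $L_i$ give a regular left inverse $L$ of $D_2$. Replacing $L$ by $L(1-SD)$, we may assume that $LS=0$. The regular operator
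\[
\varepsilon:=1-SD-D_2L
\]
satisfies $\varepsilon^2=\varepsilon$, $D\varepsilon=0$ and $\varepsilon D_2=0$. We must show that $\varepsilon=0$.

Let $\Gamma'\subset\Gamma$ be a normal subgroup of finite index. Summing coefficients over the cosets of $\Gamma'$, we obtain operators on powers of $Q':=\bigoplus_{\Gamma/\Gamma'}Q$ which satisfy the same identities. In particular, $K(Q')$ is exact in degrees $0$ and $2$. The operator $V_z$ is compact on $Q'$. So $Q'$ is the direct sum of the finite dimensional generalized kernel of $1-V_z$ and a closed subspace on which $1-V_z$ is invertible. Both summands are stable under the $V_{t_i}$. On the second summand $1-V_{t_1}$ is invertible, so its Koszul complex is exact. The Koszul complex of the first summand has Euler characteristic zero. Hence $K(Q')$ is also exact in degree $1$. The image of $\varepsilon$ on $Q'^{\,2}$ thus lies in the image of $D_2$, and $\varepsilon=\varepsilon^2=0$ on $Q'^{\,2}$.

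Suppose that $\varepsilon\ne0$ on $\cB^2$. Only finitely many $\gamma$ satisfy $\|\varepsilon_\gamma\|=\|\varepsilon\|$, and we can choose $\Gamma'$ so that they lie in distinct cosets. By the ultrametric inequality, $\varepsilon$ is then nonzero on $Q'^{\,2}$. This is a contradiction.
\end{proof}

\section{Whittaker cohomology}\label{sec:whittaker}

The aim of this section is the following result, in which $r$ is arbitrary. We filter $\cB$ in \S\ref{ss:bruhat}, define a cohomology theory in \S\ref{ss:functor}, and evaluate it on the graded pieces in \S\ref{ss:compute}.

\subsection{The Bruhat filtration}\label{ss:bruhat}

\begin{prop}\label{prop:nonzero}
If $\delta$ is positive and generic, then $K(\cB)$ has no contracting homotopy consisting of regular operators.
\end{prop}

For $w\in W$, let $X_w:=BwI/I$ and $Y_w:=\ov B\backslash\ov Bw^{-1}B$. The set $\Omega_{wI}$ lies in the chart $\ov B\backslash\ov BNw^{-1}\simeq N$, in which the cell $Y_w$ is $N\cap w^{-1}Nw$. A suitable element of $T$ contracts this chart to its origin. So any other cell meeting the chart has $Y_w$ in its closure. It follows that for $x\in X_w$, the cell $Y_w$ is the unique cell of least dimension meeting $\Omega_x$.

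A successor $y$ of $x\in X_w$ therefore lies in $X_w$ if $\Omega_y$ meets $Y_w$. Otherwise it lies in some $X_{w'}$ with $\dim Y_{w'}>\dim Y_w$. Ordering the cells by decreasing dimension gives a filtration of $\cB$ that is stable under $B$ and the $V_t$. Its graded pieces are $\cB_w:=\csum_{x\in X_w}\cA_x$, and its first step is $\cB_1$. On $\cB_w$, the operator $V_t$ is given by those terms of \eqref{eq:cut} in which $n$ can be chosen in $N_0\cap w^{-1}Nw$.

Put $I_w:=I\cap w^{-1}Bw=T_0(I\cap w^{-1}Nw)$. Let $\cF$ be a quotient of two closed subspaces of $\cA_s$, both stable under $I_w$ and all $\tau_t$. By the preceding description, we obtain a subquotient
\[
\cB_w(\cF):=\csum_{bwI\in X_w}bw\cF
\]
of $\cB_w$, with commuting actions of $B$ and the $V_t$. On it we have $\|V_t\|\le|\delta(t)|^{-1}\|\tau_t|_{\cF}\|$.

\begin{lem}\label{lem:filt}
For each $w$, the space $\cA_s$ has a finite filtration by closed subspaces stable under $I_w$ and the $\tau_t$, in which each graded piece is of one of the following two types.
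\begin{enumerate}
\item[(a)] A space on which $\tau_z$ has spectral radius less than $|\delta(z)|$.
\item[(b)] A line on which $I\cap w^{-1}Nw$ acts trivially and $T_0$ acts by $\delta\beta^{-1}$, where $\beta$ is a sum of positive absolute roots or zero.
\end{enumerate}
For $w=1$, we may assume that the first step is $Ee$ and that no other line has $\beta=0$.
\end{lem}

\begin{proof}
The subvariety $\mathbf Z:=\mathbf N\cap w^{-1}\mathbf Nw$ of the big cell is the orbit of the base point under $w^{-1}\mathbf Bw$. Let $\cJ^i\subset\cA_s$ consist of the functions vanishing to order at least $i$ at every point of $N_0\cap\mathbf Z$. These subspaces are closed and stable under $I_w$ and the $\tau_t$. For large $k$ we have $F\cap\cJ^k=0$, so $\cJ^k$ is of type (a) by Lemma \ref{lem:tau}(3).

Let $i<k$. The image of $\cP\cap\cJ^i$ in $\cJ^i/\cJ^{i+1}$ is the space of regular sections of the $i$-th symmetric power of the conormal bundle of $\mathbf Z$. This is an algebraic representation of $w^{-1}\mathbf Bw$, and $\tau_t$ acts on it as $t^{-1}$. The group $I_w$ acts through this representation, twisted by the character $\delta$ of $T_0$. Indeed, if $y\in\mathbf Z$ and $n\in w^{-1}\mathbf Nw$, then $yn\in\ov{\mathbf N}\mathbf Z$, so no value of $\delta$ enters the action of $n$.

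The image of $F\cap\cJ^i$ lies in a finite dimensional subrepresentation $F_i$. The quotient of $\cJ^i/\cJ^{i+1}$ by $F_i$ is a quotient of $F'\cap\cJ^i$, so it is of type (a). The group $w^{-1}\mathbf Bw$ is split solvable over $E$, so $F_i$ has a stable flag. Its weights are weights of $E[\mathbf N]$, so its graded pieces are of type (b).

For $w=1$ we have $\cJ^1=0$. We take $F_0$ to contain $e$ and begin the flag with $Ee$, which is the zero weight space of $E[\mathbf N]$.
\end{proof}

In this way $\cB$ acquires a finite filtration with graded pieces $\cB_w(\cF)$. Its first step is $\cM_0:=\cB_1(Ee)$.

\subsection{A cohomology theory}\label{ss:functor}
Let $\K$ be the completion of $E(\mu_{p^\infty})$. Choose a homomorphism $\ell:\mathbf N\to\mathbf G_a$ over $\Qp$ which is nonzero on the root subgroup of each $\alpha\in\Delta$. Let $\psi:N\to\K^\times$ be its composite with an isomorphism $\Qp/\Zp\simeq\mu_{p^\infty}$.

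Choose $c\ne1$ in $1+2p\Zp$, so close to $1$ that $\zeta\mapsto\zeta^{c^2}$ defines an element $\sigma$ of the inertia group of $E(\mu_{p^\infty})/E$. Let $E'$ be its fixed field. Then $E(\mu_{p^\infty})/E'$ is a totally ramified $\Zp$-extension, and the following result applies.

\begin{thm}[{Tate \cite[Prop.~7]{Tate}}]\label{thm:tate}
The operator $\sigma-1$ on $\K$ has kernel $E'$, and $E'$ maps isomorphically onto its cokernel. If $\lambda\in E'$ is a principal unit that is not a root of unity, then $\lambda\sigma-1$ is bijective on $\K$.
\end{thm}

Put $u:=\nu(c)$. Let $A\simeq\Zp$ be the closed subgroup generated by $u$, and let $H:=AN$. We let $n\in N$ act on $\K$ by $\psi(n)$, and $u$ by $\delta(u)^{-1}\sigma$. Since $\ell(unu^{-1})=c^2\ell(n)$, this makes $\K$ a unitary representation of $H$. As $A\subset T_0$, the $H$-orbits on $X$ are the $N$-orbits. The stabilizer of $x=twI$ is the compact open subgroup $H_x=AN_x$ of $H$, where $N_x$ is its stabilizer in $N$.

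Let $\cM=\csum_x\cM_x$ be a quotient of two steps of our filtration of $\cB$. Define $C^q(\cM)$ to be the space of families of continuous maps
\[
c_x:H^q\to\cM_x\widehat\otimes_E\K\qquad(x\in X)
\]
such that $\sup_{x\in O}\|c_x\|$ is finite for every $H$-orbit $O$ and tends to $0$ as $O$ varies. The usual differential on inhomogeneous cochains makes $C^\bullet(\cM)$ a complex, on which the $V_t$ act. Let $\mathbb H(\cM)$ be the cohomology of the total complex of the Koszul complex of the $1-V_{t_i}$ on $C^\bullet(\cM)$.

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item A short exact sequence of such subquotients gives a long exact sequence for $\mathbb H$.
\item If $K(\cB)$ has a regular contracting homotopy, then $\mathbb H(\cB)=0$.
\item If $\cF$ is of type (a), then $\mathbb H(\cB_w(\cF))=0$.
\item The complex $C^\bullet(\cM)$ is homotopy equivalent to $\csum_{x\in H\backslash X}C^\bullet_{\mathrm{cont}}(H_x,\cM_x\widehat\otimes\K)$.
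\end{enumerate}
\end{lem}

\begin{proof}
(1) The exact sequences of fibres split as Banach spaces. The splittings can be taken uniformly bounded, since there are finitely many such sequences up to isometry.

(2) A regular operator acts on bounded families $(c_x)$ by the same convergent sums that define it on $\cB$. Suppose that it has finitely many nonzero coefficients. Then there is a compact set $C\subset G$ such that it moves each point $gI$ only to points of $gCI/I$. So it preserves the property of being supported on finitely many $H$-orbits. Passing to norm limits, we see that every regular operator acts on $C^q(\cB)$, compatibly with composition. The Koszul complex of $C^q(\cB)$ is therefore exact for every $q$, and so is the total complex.

(3) For large $m$ we have $\|V_z^m\|<1$ on $\cB_w(\cF)$ and on its cochains. Thus $1-V_z^m$ is an automorphism of the cochain complex, and so is its factor $1-V_{t_1}$.

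(4) This is Shapiro's lemma on each orbit. Since $H_x$ is open, there is a continuous $H_x$-equivariant retraction $H\to H_x$. The resulting chain maps and homotopies have norm at most $1$, so they pass to the completed direct sum.
\end{proof}

\subsection{The contribution of a line}\label{ss:compute}
Let $\Sigma$ be the set of $t\in T/T_0$ such that $\psi$ is trivial on $tN_0t^{-1}$. It is nonempty and stable under $T^+$. For $x\in X_1$, let $1_x\in\cA_x$ be the element whose restriction to $N$ is the indicator function of $\Omega_x$. For $t\in\Sigma$, define $W_t\in C^0(\cM_0)$ by
\[
(W_t)_{ntI}:=1_{ntI}\otimes\psi(n)\qquad(n\in N),
\]
and let its other components be zero. This element is $H$-invariant. Since $1_{tI}=\delta(t)^{-1}te$, we have $\|W_t\|=|\delta(t)|^{-1}$.

\begin{lem}\label{lem:line}
Let $\delta$ be generic, and let $\cM=\cB_w(\cF)$ be a graded piece with $\cF$ of type (b). If $\cM\ne\cM_0$, then $C^\bullet(\cM)$ is exact. The complex $C^\bullet(\cM_0)$ has cohomology only in degrees $0$ and $1$. Both groups are isomorphic to $\csum_{t\in\Sigma}E'W_t$, compatibly with the $V_t$.
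\end{lem}

\begin{proof}
We use Lemma \ref{lem:formal}(4). At $x=twI$, the coefficient module is $\K$, on which $N_x$ acts by $\psi$ and $u$ acts by $\lambda\sigma$, where
\[
\lambda=(\delta\beta^{-1})(w^{-1}uw)\,\delta(u)^{-1}.
\]
To pass to the completed direct sum, we must bound primitives of coboundaries independently of $t$.

Suppose first that $\psi$ is nontrivial on $N_x$. Let $P$ be a compact open subgroup of an $n$-dimensional unipotent group over $\Qp$, acting on $M=\mathcal O_\K/p^k$ through a nontrivial smooth character. We claim that $p^{2^n}$ kills $H^*(P,M)$. Let $Z\simeq\Zp$ be the intersection of $P$ with a central line. If the character is nontrivial on $Z$, then a central element acts by a $p$-power root of unity $\zeta\ne1$. The cohomology is then killed by $\zeta-1$, which divides $p$. Otherwise $H^0(Z,M)$ and $H^1(Z,M)$ are both isomorphic to $M$ as $P/Z$-modules, and the claim follows by induction from the Hochschild--Serre spectral sequence.

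Since $A$ has cohomological dimension one, $H^*(H_x,\mathcal O_\K/p^k)$ is killed by $p^a$ with $a=2^{\dim N+1}$, for all $k$. So an integral cocycle $f$ satisfies $p^af=dg+p^{a+1}f'$, with $g$ integral and $f'$ an integral cocycle. By iteration, $p^af$ has an integral primitive. Hence these orbits contribute no cohomology.

Suppose now that $\psi$ is trivial on $N_x$. Conjugation by $t$ identifies the cochain complex isometrically with one that is independent of $t$. We will see that its cohomology is finite dimensional, so the open mapping theorem gives the required bound. By Lazard \cite[V.2.4.10]{Laz}, $H^q(N_x,\Qp)$ is a subquotient of $\bigwedge^q\fn^*$. Thus $u$ acts on it semisimply, with eigenvalues $c^{-m}$ for integers $m\ge0$, and $m>0$ when $q>0$. We have $H^q(N_x,\K)=H^q(N_x,\Qp)\otimes\K$. By Theorem \ref{thm:tate}, an eigenspace contributes to $H^*(H_x,\K)$ only if $\lambda c^{-m}$ is a root of unity. Taking logarithms, this means that
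\[
\langle\kappa,w^{-1}\nu-\nu\rangle=\langle\beta,w^{-1}\nu\rangle+m .
\]
The right side is an integer, so $w=1$ by Definition \ref{def:generic}(2). Then $\langle\beta,\nu\rangle+m=0$, which forces $\beta=0$ and $q=0$. Therefore $\cM=\cM_0$ and $t\in\Sigma$.

In this last case $\lambda=1$. Theorem \ref{thm:tate} gives $H^0(H_x,\K)=E'$. It also shows that cup product with the homomorphism $H\to A\simeq\Zp$ is an isomorphism from $H^0$ to $H^1$, and the higher groups vanish. This cup product commutes with the $V_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
By Lemmas \ref{lem:filt}, \ref{lem:formal} and \ref{lem:line}, we have $\mathbb H(\cB)=\mathbb H(\cM_0)$. The part of highest degree of this group is
\[
\mathcal W\Big/\sum_i(1-V_{t_i})\mathcal W,\qquad\text{where }\mathcal W:=\csum_{t\in\Sigma}E'W_t .
\]
By Lemma \ref{lem:formal}(2), it suffices to show that this quotient is nonzero.

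Let $t\in\Sigma$ and $t'\in T^+$. Each point of $Ntt'I/I$ is a $t'$-successor of exactly one point of $NtI/I$. Since $\psi$ is trivial on $tN_0t^{-1}$, we get $V_{t'}W_t=W_{tt'}$.

The character $\psi$ is nontrivial on each simple root subgroup, so each $|\alpha|$ with $\alpha\in\Delta$ is bounded above on $\Sigma$. As $\delta$ is positive, $|\delta|=\prod|\alpha|^{s_\alpha}$ is bounded above on $\Sigma$ too. The norms $\|W_t\|$ are thus bounded away from zero. It follows that $\sum a_tW_t\mapsto\sum a_t$ is a well-defined nonzero linear form on $\mathcal W$, and it vanishes on the image of each $1-V_{t_i}$.
\end{proof}

\section{Existence of invariant seminorms}\label{sec:proof}

We first combine \S\ref{sec:lattice} and \S\ref{sec:whittaker} for simply connected groups, and then pass to arbitrary quasi-split groups.

\subsection{The simply connected case}

\begin{prop}\label{prop:sc}
Let $\mathbf G$ be a product of quasi-split, semisimple, simply connected groups of relative rank one or two. If $\delta$ is positive, then $\widehat{\PS}(\delta)\ne0$.
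\end{prop}

\begin{proof}
Suppose first that $r\le2$ and that $\widehat{\PS}(\delta)=0$. Then $D$ has dense image by Proposition \ref{prop:pres}. By Lemma \ref{lem:open}, we may assume in addition that $\delta$ is generic. Now Propositions \ref{prop:contract} and \ref{prop:nonzero} contradict each other.

In general, choose $I$ and $\fg_0$ to be products, and use the same $s$ for every factor. Then $\cB$ is the completed tensor product of the corresponding spaces for the factors. The tensor product of maps as in Proposition \ref{prop:pres}(2) is again such a map.
\end{proof}

\subsection{The general case}
Let $\mathbf G$ now be any quasi-split connected reductive group over $\Qp$.

\begin{thm}\label{thm:main}
If $\widehat{\PS}(\delta)\ne0$, then $\delta$ is positive. Conversely, suppose that $\delta$ is positive and that every connected component of its support has at most two vertices. Then $\widehat{\PS}(\delta)\ne0$.
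\end{thm}

\begin{proof}
Let $M$ be a standard Levi subgroup, and let $M^{\mathrm{sc}}$ be the group of points of the simply connected cover of its derived group. Write $\PS_M(\delta)$ for the principal series of $M$. The two groups have the same flag manifold, so pullback identifies $\PS_M(\delta)$ with a principal series of $M^{\mathrm{sc}}$. The centre $Z_M$ acts on $\PS_M(\delta)$ by $\delta$. Together with the image of $M^{\mathrm{sc}}$, it generates a normal subgroup of finite index in $M$.

Suppose that $\widehat{\PS}(\delta)\ne0$, and take $M=G$. Then $|\delta|=1$ on $Z_G$, and the pullback of $\delta$ to $G^{\mathrm{sc}}$ is positive by Proposition \ref{prop:pres}. Hence $\delta$ is positive.

For the converse, let $M$ be the Levi subgroup whose set of simple roots is the support of $\delta$. Then $|\delta|=1$ on $Z_M$. The simple factors of $M^{\mathrm{sc}}$ correspond to the connected components of the support. By Proposition \ref{prop:sc}, or trivially if $M=T$, the space $\PS_M(\delta)$ has a nonzero continuous seminorm invariant under $M^{\mathrm{sc}}$. It is also invariant under $Z_M$. The maximum of its finitely many $M$-translates is an $M$-invariant seminorm $\|\cdot\|_M$.

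Let $\ov P=M\ov B$. Restriction of functions to $M$ is a continuous $\ov P$-equivariant surjection $\PS(\delta)\to\PS_M(\delta)$. Put
\[
\|f\|:=\sup_{g\in G}\|(gf)|_M\|_M .
\]
The quantity under the supremum depends only on $\ov Pg$, so the supremum may be taken over a compact subset of $G$. Compact subsets act equicontinuously on $\PS(\delta)$. Therefore $\|\cdot\|$ is a continuous seminorm, and it is nonzero and $G$-invariant.
\end{proof}

\begin{cor}\label{cor:norm}
Suppose that $\#\Delta\le2$ and that $\PS(\delta)$ is topologically irreducible. The latter holds, for example, if $\langle\kappa,\beta^\vee\rangle\notin\Z$ for all absolute roots $\beta$. Then $\PS(\delta)$ has a continuous $G$-invariant norm if and only if $\delta$ is positive.
\end{cor}

\begin{proof}
The kernel of a continuous invariant seminorm is a closed subrepresentation, so the equivalence follows from Theorem \ref{thm:main}. By Orlik--Strauch \cite{OS}, $\PS(\delta)$ is topologically irreducible whenever the Verma module $U(\fg)\otimes_{U(\ov{\mathfrak b})}(-\kappa)$ is simple. This is the case under the stated condition on $\kappa$.
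\end{proof}

\end{document}
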